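\documentclass[a4paper,oneside,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\hd}{\mathrm{hd}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hB}{\widehat{B}}
\renewcommand*\labelenumi{(\theenumi)}

\title{Commensurations of the automorphism group \\ of a free product}
\author{Claude}
\date{Autonomous unpublished manuscript}

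\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group which is a free product of at least three nontrivial groups. We prove that $\Aut(G)$ is complete, which extends the theorem of Dyer and Formanek from free groups to free products. Unless $G$ is the free product of three groups of order $2$, we prove that the natural map $\Aut(G) \to \Comm(\Aut(G))$ is an isomorphism, and that $G$ is determined among these groups by the commensurability class of $\Aut(G)$. Nothing more is assumed about the factors. The number three is optimal and the exception is necessary.
\end{abstract}

\section{Introduction}

The isomorphisms between finite index subgroups of a group $\Gamma$, considered up to restriction to smaller finite index subgroups, form a group $\Comm(\Gamma)$, called the \emph{abstract commensurator} of $\Gamma$. Conjugation defines a natural homomorphism $\Gamma \to \Comm(\Gamma)$. If it is an isomorphism, then $\Gamma$ is in particular \emph{complete}: its center is trivial and all its automorphisms are inner.

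Automorphism groups are a classical source of such rigidity. Dyer and Formanek \cite{DF} proved that the automorphism group of the free group $F_N$ is complete for $N \geq 2$ (see \cite{BV} for another proof, and \cite{Tol} for free groups of infinite rank). After Ivanov's computation of the commensurators of mapping class groups \cite{Iva}, the equality $\Comm(\Out(F_N))=\Out(F_N)$ was established by Farb and Handel \cite{FH} for $N \geq 4$ and by Horbez and Wade \cite{HW} for $N=3$. Bridson and Wade \cite{BW} then showed that $\Comm(\Aut(F_N))=\Aut(F_N)$ for $N \geq 3$. For the free product $W_n$ of $n$ groups of order $2$, Guerch proved that $\Aut(W_n)$ is complete when $n \geq 4$ \cite{Gue1} and that $\Comm(\Out(W_n))=\Out(W_n)$ when $n \geq 5$ \cite{Gue2}.

In these results on free products, all the factors are cyclic. To our knowledge, it has remained open whether the theorems of Dyer--Formanek and Bridson--Wade hold for free products of arbitrary finitely generated groups. We show that they do as soon as there are three factors.

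\begin{theo}\label{Theo main}
Let $G$ and $H$ be finitely generated groups, each of which is a free product of at least three nontrivial groups, and neither of which is isomorphic to $W_3$. Every isomorphism from a finite index subgroup of $\Aut(G)$ to a finite index subgroup of $\Aut(H)$ is induced by a unique isomorphism $G \to H$. In particular, the natural homomorphism
$$\Aut(G) \to \Comm(\Aut(G))$$
is an isomorphism.
\end{theo}

The group $\Aut(W_3)$ is isomorphic to $\Aut(F_2)$ (see \cite{PRW}), so it is complete by \cite{DF}. Thus there is no exception in the following statement.

\begin{coro}\label{Coro complete}
If a finitely generated group $G$ is a free product of at least three nontrivial groups, then $\Aut(G)$ is complete.
\end{coro}

Theorem~\ref{Theo main} is false for $W_3$, because $\Aut(F_2)$ has index $5$ in its abstract commensurator \cite[Theorem~6.6]{BW}. Both statements are false for two factors. Indeed, the automorphism group of a free product of two finite groups is virtually free, and $\Aut(W_2) \simeq W_2$ is not complete.

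We prove a relative version of Theorem~\ref{Theo main}. Let $G=G_1 \ast \ldots \ast G_k \ast F_r$ be a finitely generated group, where the $G_i$ are nontrivial and $k+r \geq 2$. The set of conjugacy classes $\cF=\{[G_1],\ldots,[G_k]\}$ is a \emph{free factor system}, and $k+r$ is the \emph{rank} of $(G,\cF)$. Let $\Aut(G,\cF)$ be the group of automorphisms which preserve each class $[G_i]$. Let $\Aut(G,\cF^{(t)})$ be the subgroup of those which act on each $G_i$ as the conjugation by some element of $G$. We say that a subgroup $\Gamma$ of $\Aut(G)$ is \emph{$\cF$-full} if it contains a finite index subgroup of $\Aut(G,\cF^{(t)})$ and has a finite index subgroup contained in $\Aut(G,\cF)$.

\begin{theo}\label{Theo relative}
Let $(G,\cF)$ and $(H,\cH)$ have rank at least $3$, where $G$ and $H$ are finitely generated and not isomorphic to $W_3$. Let $\theta$ be an isomorphism from an $\cF$-full subgroup $\Gamma$ of $\Aut(G)$ to an $\cH$-full subgroup of $\Aut(H)$. There exists a unique isomorphism $f \colon G \to H$ such that $\theta(\gamma)=f \gamma f^{-1}$ for every $\gamma \in \Gamma$.
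\end{theo}

For instance, let $x_1,\ldots,x_n$ be a basis of $F_n$, and let $\Sigma\Aut(F_n)$ be the group of automorphisms sending each $x_i$ to a conjugate of some $x_j^{\pm 1}$. This is the extended loop braid group. It contains the loop braid group and the McCool group of basis-conjugating automorphisms as finite index subgroups (see \cite{Dam}).

\begin{coro}\label{Coro loop}
For $n \geq 3$, the natural homomorphism $\Sigma\Aut(F_n) \to \Comm(\Sigma\Aut(F_n))$ is an isomorphism.
\end{coro}

Let us describe the proof of Theorem~\ref{Theo relative}. In \cite{HW,Gue2,BW}, stabilizers of free splittings are recognized with the help of direct products of free groups with the largest possible number of factors, and the conclusion comes from the rigidity of a graph. Such a count is not available here, since the $G_i$ may contain direct products of arbitrarily many free groups. Our first step is the following statement.

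\begin{theo}\label{Theo inner}
Under the hypotheses of Theorem~\ref{Theo relative}, the subgroups $\theta(\Gamma \cap \Inn(G))$ and $\Inn(H)$ of $\Aut(H)$ are commensurable.
\end{theo}

A decomposition $G=A \ast B$ provides two commuting copies of $A$ in $\Aut(G)$: the inner automorphisms by elements of $A$, and the twists, which conjugate $B$ by elements of $A$. We use decompositions in which $B$ is a single factor, as Guerch does for $W_n$ in \cite{Gue2}. Through $\theta$, these commuting groups act on a relative free factor graph of $H$. By an argument of Horbez and Wade \cite{HW}, also used in \cite{Gue2} and based on the work of Guirardel and Horbez \cite{GH1,GH2}, this produces an invariant tree. From the tree we extract fixed elements in $H$ or an invariant free factor of $H$ (Proposition~\ref{Prop commuting}). It follows that the normal subgroup $\theta^{-1}(\Inn(H))$ meets the stabilizer of every conjugate of $A$ (Proposition~\ref{Prop stabilizer}). On the other hand, this normal subgroup is too small to meet both copies of $A$ (Proposition~\ref{Prop diagonal}). Combining these two facts along the Bass--Serre tree of $A \ast B$ proves Theorem~\ref{Theo inner}.

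At this point $\theta$ is induced by an isomorphism between finite index subgroups of $G$ and $H$. The second step extends it to $G$. For this we prove, by an elementary argument with normal forms, that a commensuration of $G$ which commutes with the automorphisms of $G$ modulo inner ones is itself inner (Proposition~\ref{Prop central}).

\section{Preliminaries}

\subsection{Commensurations}

A \emph{commensuration} of a group $G$ is an element of $\Comm(G)$. We use the same letter for a commensuration and for an isomorphism representing it. Two subgroups of $G$ are \emph{commensurable} if their intersection has finite index in both, and $\Comm(G)$ acts on the set of commensurability classes of subgroups. If $K$ has finite index in $G$, restriction identifies $\Comm(G)$ with $\Comm(K)$.

We write $\ad_g$ for the automorphism $x \mapsto gxg^{-1}$, and $[x,y]=xyx^{-1}y^{-1}$. If $g$ lies in the domain of a commensuration $f$, then $f \, \ad_g \, f^{-1}=\ad_{f(g)}$ in $\Comm(G)$. For $\phi \in \Aut(G)$ and $g \in G$, we set
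$$\phi^g=\ad_g \, \phi \, \ad_g^{-1}=\ad_{g\phi(g)^{-1}} \, \phi.$$

\subsection{Free factors and free factor systems}\label{Section free factors}

Let $G=G_1 \ast \ldots \ast G_k \ast F_r$ and $\cF$ be as in the introduction. A \emph{peripheral subgroup} is a conjugate of some $G_i$. A decomposition $G=A \ast B$ is \emph{relative to $\cF$} if each $G_i$ is conjugate into $A$ or into $B$. In this case $A$ is a \emph{free factor} of $(G,\cF)$.

We use the following standard consequences of the Kurosh subgroup theorem. Free factors are malnormal, and each of them is a free product of finitely many peripheral subgroups and of a free group. An intersection of free factors is a free factor, and chains of free factors have bounded length. Hence every subgroup $X$ lies in a smallest free factor, its \emph{support}, and some finitely generated subgroup of $X$ has the same support as $X$. An element of $\Aut(G,\cF)$ which preserves $X$ preserves its support.

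We write $\cF \leq \cF'$ if every group of $\cF$ is conjugate into a group of $\cF'$. Ascending chains of free factor systems are finite. The system $\cF$ is \emph{sporadic} if $G=G_1 \ast G_2$ or $G=G_1 \ast F_1$. The Bass--Serre tree of the free product $G_1 \ast G_2$, or of the HNN extension of $G_1$ over the trivial group, is then canonical: the action of $G \simeq \Inn(G)$ on this tree extends to $\Aut(G,\cF)$ (see \cite{GL,GH2}).

A subgroup of $G$ is \emph{elementary} if it is virtually cyclic (possibly finite) or contained in a peripheral subgroup.

\begin{lem}\label{Lem elementary}
\begin{enumerate}
\item Let $g \in G-\{1\}$. Either $g$ lies in a unique peripheral subgroup, which contains the centralizer of $g$, or the centralizer of $g$ is infinite cyclic. In particular, a nonelementary subgroup has trivial centralizer.
\item A nontrivial subgroup normalized by a nonelementary subgroup is nonelementary. So is a finite index subgroup of a nonelementary subgroup.
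\item Let $A$ be nonelementary and let $A_0$ have finite index in $A$. Finitely many nontrivial subgroups of $A$, all normalized by $A_0$, have nontrivial intersection.
\item Let $E$ be a nonelementary subgroup normalized by a subgroup $L$. An automorphism of $G$ which is the identity on a finite index subgroup of $E$ is the identity on $L$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $G$ acts on a tree with trivial edge stabilizers whose nontrivial vertex stabilizers are the peripheral subgroups. A nontrivial element either fixes a unique vertex, or has an axis on which its centralizer acts freely by translations. This gives $(1)$. A nontrivial elementary subgroup fixes a unique vertex or preserves a unique line, so its normalizer is elementary. This gives the first half of $(2)$, and the second half follows by considering the normal core.

For $(3)$, by induction it suffices to consider two subgroups. Their intersections with $A_0$ are normal in $A_0$, and nonelementary by $(2)$. They do not commute by $(1)$, so they intersect nontrivially.

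For $(4)$, suppose that $\phi$ is the identity on the finite index subgroup $E_0$ of $E$, and let $l \in L$. Then $l^{-1}\phi(l)$ centralizes $E_0 \cap l^{-1}E_0l$, so it is trivial by $(1)$ and $(2)$.
\end{proof}

By $(4)$, if $G$ is nonelementary, then $\Aut(G) \to \Comm(G)$ is injective. We then regard $\Aut(G)$ as a subgroup of $\Comm(G)$.

\subsection{Groups of twists}\label{Section twists}

Let $G=A \ast B$ be a decomposition relative to $\cF$, with $A$ and $B$ nontrivial. For $a \in A$, the \emph{twist} $\tau_a$ is the automorphism which is the identity on $A$ and sends $b \in B$ to $a^{-1}ba$ (compare \cite{Lev}). We set
$$\delta_a=\ad_a \, \tau_a.$$
This automorphism is the conjugation by $a$ on $A$ and the identity on $B$. The maps $\tau$ and $\delta$ are homomorphisms $A \to \Aut(G,\cF^{(t)})$. The map $\tau$ is injective and $\tau(A)$ commutes with $\ad(A)$. For $g \in G$, $a,u \in A$ and $b \in B$, we have
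\begin{equation}\label{Eq delta}
\delta_a^{gb}=\delta_a^g \qquad \text{and} \qquad \delta_a^{gu}=\ad_{uau^{-1}}^g \, \tau_a^g .
\end{equation}
The automorphisms $\tau_a^g$ and $\delta_a^g$ play the roles of $\tau_a$ and $\delta_a$ for the conjugate decomposition $G=gAg^{-1} \ast gBg^{-1}$.

An element $x \in G-A$ has a unique normal form $x=a_0b_1a_1 \ldots b_ma_m$, with $m \geq 1$, $b_j \in B-\{1\}$, $a_j \in A$, and $a_j \neq 1$ for $0<j<m$. We set $\hd(x)=a_0$. Since $\tau_a(x)=(a_0a^{-1})b_1(aa_1a^{-1}) \ldots b_m(aa_m)$, we have, for all $a,a',a'' \in A$,
\begin{equation}\label{Eq head}
\hd(a' \, \tau_a(x) \, a'')=a' \, \hd(x) \, a^{-1}.
\end{equation}
In particular, if $a \neq 1$, the fixed subgroup of $\tau_a$ is $A$. Normal forms also show that, if $A_0 \subseteq A$ is nonelementary, the fixed subgroup of $\delta(A_0)$ is $B$.

\begin{defi}
A decomposition $G=A \ast B$ relative to $\cF$ is \emph{admissible} if $A$ is nonelementary and $B$ is either a peripheral subgroup or a nonperipheral infinite cyclic group $\langle t \rangle$.
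\end{defi}

In the second case we also use the automorphisms $\lambda_a$, $\rho_a$ and $\epsilon$ which are the identity on $A$ and send $t$ to $a^{-1}t$, $ta$ and $t^{-1}$ respectively. The maps $\lambda$ and $\rho$ are injective homomorphisms $A \to \Aut(G,\cF^{(t)})$ with commuting images, and
\begin{equation}\label{Eq rho}
\epsilon\lambda_a\epsilon^{-1}=\rho_a, \qquad \rho_a^g=\ad_a^{gt} \, \rho_a^{gt}.
\end{equation}

\begin{lem}\label{Lem fixator}
Let $G=A \ast B$ be admissible and let $\phi \in \Aut(G,\cF)$ be the identity on $A$. If $B$ is peripheral, then $\phi=\tau_a\beta$, where $a \in A$ and $\beta$ is the identity on $A$ and preserves $B$. Such a $\beta$ commutes with $\tau(A)$. If $B=\langle t \rangle$ is nonperipheral, then $\phi \in (\lambda(A) \times \rho(A)) \rtimes \langle \epsilon \rangle$.
\end{lem}

\begin{proof}
The automorphism $\phi$ acts on the canonical tree of the sporadic system $\{[A],[B]\}$ in the first case, and of $\{[A]\}$ in the second. It fixes the vertex $A$, so it permutes its neighbours. Hence $\phi(B)=a^{-1}Ba$ for some $a \in A$ in the first case, and $\phi(t) \in At^{\pm 1}A$ in the second.
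\end{proof}

The next lemma is the only reason for excluding $W_3$.

\begin{lem}\label{Lem two cases}
Suppose that $(G,\cF)$ has rank at least $3$ and that $G$ is not isomorphic to $W_3$. Then one of the following holds.
\begin{itemize}
\item[$(Z)$] There is an admissible decomposition $G=A \ast \langle t \rangle$ with $\langle t \rangle$ nonperipheral.
\item[$(P)$] We have $G=\hB \ast C \ast B$, where $B$ and $\hB$ are peripheral and, setting $A=\hB \ast C$ and $\hA=C \ast B$, both decompositions $G=A \ast B$ and $G=\hA \ast \hB$ are admissible.
\end{itemize}
\end{lem}

\begin{proof}
A free product of at least two of the $k+r$ factors of $G$ is nonelementary unless it is isomorphic to $W_2$. If $k \leq 1$, then $r \geq 2$ and $(Z)$ holds. If $k \geq 2$, we can choose two of the $G_i$ so that the free product $C$ of the remaining factors has more than two elements. Then $(P)$ holds.
\end{proof}

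\subsection{The free factor graph and arational trees}

Let $\cH$ be a nonsporadic free factor system of a finitely generated group $H$. We denote by $\Out(H,\cH)$ and $\Out(H,\cH^{(t)})$ the images of $\Aut(H,\cH)$ and $\Aut(H,\cH^{(t)})$ in $\Out(H)$. The group $\Out(H,\cH)$ acts by isometries on the \emph{free factor graph} $\FF(H,\cH)$. This is a Gromov hyperbolic graph whose vertices are the free splittings of $H$ relative to $\cH$. Its boundary is described in \cite{GH2} in terms of certain minimal isometric actions of $H$ on $\mathbb{R}$-trees, the \emph{arational $(H,\cH)$-trees}. We only need the properties stated in the next two results. The first is due to Guirardel and Horbez.

\begin{theo}\label{Theo GH}
Let $P$ be a subgroup of $\Out(H,\cH)$.
\begin{enumerate}
\item \textup{(The main theorems of \cite{GH2}.)} If $P$ is finitely generated, then either $P$ contains a loxodromic isometry of $\FF(H,\cH)$, or a finite index subgroup of $P$ preserves a free factor system strictly larger than $\cH$.
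\item \textup{(\cite{GH2} and \cite[Proposition~13.5]{GH1}.)} If $P$ fixes a point of $\partial_{\infty}\FF(H,\cH)$, then a finite index subgroup of $P$ fixes the homothety class of an arational tree.
\item \textup{(\cite[Section~6]{GH2}.)} An element of $\Out(H,\cH)$ which fixes the isometry class of an arational tree has a power which fixes a free splitting relative to $\cH$. In particular, it is not loxodromic.
\end{enumerate}
\end{theo}

The second is due to Horbez (see \cite[Section~4]{Hor1} and \cite[Section~4]{Hor2}, and also \cite{GH1}). A \emph{direction} at a point $x$ of a tree $T$ is a connected component of $T-\{x\}$. All arcs are assumed to be nondegenerate.

\begin{prop}\label{Prop arational}
Let $T$ be an arational $(H,\cH)$-tree.
\begin{enumerate}
\item Arc stabilizers are trivial, and $T$ is \emph{mixing}: given arcs $I$ and $J$, finitely many $H$-translates of $J$ cover $I$.
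\item The stabilizer of a point $x$ is a peripheral subgroup or is cyclic (possibly trivial). It has finitely many orbits of directions at $x$.
\end{enumerate}
\end{prop}

If the outer class of $\phi \in \Aut(H,\cH)$ fixes the homothety class of an arational tree $T$, there is a unique homothety $x \mapsto \phi \cdot x$ of $T$ such that $\phi \cdot (hx)=\phi(h)(\phi \cdot x)$ for all $h \in H$ and $x \in T$. By uniqueness, the group of these automorphisms acts on $T$, and on its metric completion $\overline{T}$.

Finally, we need a theorem of Genevois and Horbez.

\begin{theo}[{\cite[Section~4]{GeH}}]\label{Theo acyl}
If $H$ is finitely generated and $\cH$ is nonsporadic, then $\Out(H,\cH)$ is acylindrically hyperbolic.
\end{theo}

\begin{coro}\label{Coro centralizer}
Suppose that $(H,\cH)$ has rank at least $3$. Let $\overline{\Gamma} \subseteq \Out(H,\cH)$ be a subgroup containing a finite index subgroup of $\Out(H,\cH^{(t)})$. Let $Q$ be an infinite normal subgroup of $\overline{\Gamma}$, and let $R \subseteq \overline{\Gamma}$ be an infinite subgroup normalized by $Q$. Then the centralizer of $R$ in $\overline{\Gamma}$ is finite.
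\end{coro}

\begin{proof}
Fix an acylindrical action of $\Out(H,\cH)$ on a hyperbolic space with two independent loxodromic elements. Call a subgroup \emph{big} if it contains two independent loxodromic elements. An infinite normal subgroup of a big subgroup is big \cite[Lemma~7.1]{Osi}. The normal subgroup $\Out(H,\cH^{(t)})$ is infinite, since it contains an infinite group of twists. So it is big, and hence so are $\overline{\Gamma}$, $Q$, $QR$ and $R$, in this order. By acylindricity, only finitely many elements commute with two independent loxodromic elements.
\end{proof}

\section{Commuting groups of automorphisms of a free product}

This section proves the following alternative. The way in which we obtain an invariant tree follows \cite[Section~6]{HW} and \cite[Section~5]{Gue2}. We then use the fact that our groups commute in $\Aut(H)$, and not only in $\Out(H)$.

\begin{prop}\label{Prop commuting}
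Let $H$ be finitely generated and let $(H,\cH)$ have rank at least $3$. Let $L$ be a finitely generated group and let $\sigma_1,\sigma_2 \colon L \to \Aut(H,\cH)$ be homomorphisms with commuting images. There is a finite index subgroup $L_0$ of $L$ such that one of the following holds.
\begin{itemize}
\item[$(a)$] The group $\sigma_1(L_0)$ preserves an infinite free factor $F \neq H$ of $(H,\cH)$ (as a subgroup, and not only up to conjugacy).
\item[$(b)$] For some $i \in \{1,2\}$, every finitely generated subgroup of $\sigma_i([L_0,L_0])$ has an infinite fixed subgroup in $H$.
\end{itemize}
\end{prop}

Fixed subgroups will come from the following lemma.

\begin{lem}\label{Lem arc}
Let $T$ be an arational tree for some nonsporadic free factor system of $H$. Let $\Lambda$ be a group of automorphisms of $H$ which acts on $T$ as above and fixes an arc $I$ pointwise. Then the fixed subgroup of $\Lambda$ is infinite.
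\end{lem}

\begin{proof}
Let $h \in H$ be such that $I \cap h^{-1}I$ is an arc, and let $\phi \in \Lambda$. For $y$ in this arc, we have $\phi(h)y=\phi \cdot (hy)=hy$. Arc stabilizers are trivial, so $\phi(h)=h$. It remains to see that there are infinitely many such $h$. Let $J$ be a subarc of $I$ which is $m$ times shorter than $I$. Finitely many translates of $J$ cover $I$, and at least $m$ of them meet $I$ in an arc. As $m$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop commuting}]
We may replace $L$ by a finite index subgroup whenever needed. Let $\cH' \geq \cH$ be a maximal free factor system among those preserved by a finite index subgroup of $\sigma_1(L)\sigma_2(L)$. We may assume that $\sigma_1(L)\sigma_2(L) \subseteq \Aut(H,\cH')$. The groups of $\cH'$ are free factors of $(H,\cH)$ distinct from $H$.

\medskip

\noindent{\bf Case 1.} The system $\cH'$ is sporadic.

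Both $\sigma_1(L)$ and $\sigma_2(L)$ act on the canonical tree $S$ of $\cH'$. Since $(H,\cH)$ has rank at least $3$, every edge of $S$ has an endpoint with infinite stabilizer in $H$. Moreover, a point with finite stabilizer lies in finitely many edges. So if $\sigma_1(L)$ fixes a point of $S$, then a finite index subgroup fixes a vertex with infinite stabilizer, and $(a)$ holds.

Otherwise, the finitely generated group $\sigma_1(L)$ contains a hyperbolic isometry of $S$. The group $\sigma_2(L)$ acts on its axis by translations, so $\sigma_2([L,L])$ fixes this axis pointwise. The axis contains infinitely many oriented edges $he$ in the $H$-orbit of one of its oriented edges $e$. An automorphism which fixes $e$ and $he$ fixes $h$, because edge stabilizers in $H$ are trivial. Hence $(b)$ holds with $i=2$.

\medskip

\noindent{\bf Case 2.} The system $\cH'$ is nonsporadic.

By Theorem~\ref{Theo GH}~$(1)$ and the maximality of $\cH'$, some element $\sigma_1(l_1)\sigma_2(l_2)$ is loxodromic on $\FF(H,\cH')$. Stable translation length is subadditive on commuting isometries. So $u=\sigma_j(l_j)$ is loxodromic for some $j$. Let $i$ be the other index. The group $\langle u \rangle\sigma_i(L)$ fixes the attracting point of $u$. By Theorem~\ref{Theo GH}~$(2)$, after replacing $u$ by a power and $L$ by a finite index subgroup, this group acts by homotheties on an arational $(H,\cH')$-tree $T$. By Theorem~\ref{Theo GH}~$(3)$, the ratio of $u$ is not $1$. Therefore $u$ has a unique fixed point $x \in \overline{T}$, and $\sigma_i(L)$ fixes $x$.

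Suppose first that $x \notin T$, or that the stabilizer of $x$ in $H$ is finite. There is a single direction of $\overline{T}$ at $x$ in the first case, and there are finitely many in the second by Proposition~\ref{Prop arational}~$(2)$. So we may assume that $\sigma_i(L)$ preserves a direction. Choose $y \in T$ in this direction. An element $\phi$ of $\sigma_i([L,L])$ is an isometry, so it fixes the arc $[x,y] \cap [x,\phi \cdot y]$ pointwise. Thus every finitely generated subgroup of $\sigma_i([L,L])$ fixes an initial segment of $[x,y]$, and $(b)$ follows from Lemma~\ref{Lem arc}.

Suppose now that $x \in T$ has an infinite stabilizer $F$. It is preserved by $\sigma_i(L)$. If $F$ is cyclic, then $\sigma_i([L,L])$ fixes $F$ pointwise and $(b)$ holds. Otherwise $[F] \in \cH'$ by Proposition~\ref{Prop arational}~$(2)$. If $\sigma_1(L)$ preserves $F$, then $(a)$ holds. If it does not, then $i=2$, and there are $l \in L$ and $h \in H$ with $\sigma_1(l)(F)=hFh^{-1} \neq F$. As $\sigma_2(L)$ commutes with $\sigma_1(l)$, it preserves $hFh^{-1}$, so it fixes the unique fixed point $hx$ of this subgroup. A homothety which fixes the distinct points $x$ and $hx$ fixes the arc between them. Hence $(b)$ holds by Lemma~\ref{Lem arc}.
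\end{proof}

\section{Invariance of the group of inner automorphisms}

In this section we prove Theorem~\ref{Theo inner}. We identify $\Gamma$ with $\theta(\Gamma)$, so that $\Gamma$ acts faithfully on both $G$ and $H$. After passing to a finite index subgroup, we may assume that $\Gamma$ lies in $\Aut(G,\cF)$ and in $\Aut(H,\cH)$. We set
$$N_G=\Gamma \cap \Inn(G), \qquad N_H=\Gamma \cap \Inn(H), \qquad K=N_G \cap N_H.$$
These are normal subgroups of $\Gamma$. We also regard $N_G$ as a finite index subgroup of $G$, and $N_H$ as a finite index subgroup of $H$. Thus $K$ is a subgroup of both $G$ and $H$. By symmetry, it suffices to show that $K$ has finite index in $N_G$. Unless stated otherwise, the notation of Section~\ref{Section twists} and the word ``elementary'' refer to $(G,\cF)$.

Fix a finite index normal subgroup $\Gamma_0$ of $\Aut(G,\cF^{(t)})$ contained in $\Gamma$. Given an admissible decomposition $G=A \ast B$, let $A_0$ be the set of $a \in A$ such that $\ad_a$ and $\tau_a$ lie in $\Gamma_0$, as well as $\lambda_a$ and $\rho_a$ when these are defined. It is a finite index normal subgroup of $A$. We will often use the following remark, in which $\sigma$ is one of $\ad^g$, $\tau^g$, $\lambda^g$, $\rho^g$.
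\begin{itemize}
\item[$(\ast)$] If $N_H$ contains an element $\sigma(a)\psi$, where $a \in A-\{1\}$ and $\psi$ commutes with $\sigma(A)$, then $N_H$ meets $\sigma(A)$ nontrivially.
\end{itemize}
Indeed, $a$ does not commute with some $u \in A_0$, and $N_H$ contains $[\sigma(a)\psi,\sigma(u)]=\sigma([a,u])$.

\subsection{Stabilizers of free factors}

\begin{prop}\label{Prop stabilizer}
Let $G=A \ast B$ be admissible. Then $N_H$ contains a nontrivial automorphism of $G$ which preserves $A$.
\end{prop}

\begin{proof}
Write $A$ as a free product of peripheral subgroups and of a free group, and consider the natural map from $A$ to the direct product of these peripheral subgroups. The intersection of its kernel with $A_0$ is a nontrivial normal free subgroup of $A$. It is nonelementary, and its support is $A$ by malnormality. It therefore contains a finitely generated nonelementary free subgroup $L$ with support $A$. If $L_0$ has finite index in $L$, the support of $[L_0,L_0]$ contains $L_0$, and then $L$, again by malnormality. So $L_0$ and $[L_0,L_0]$ have support $A$.

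We apply Proposition~\ref{Prop commuting} to the homomorphisms $\sigma_1=\ad$ and $\sigma_2=\tau$ from $L$ to $\Gamma \subseteq \Aut(H,\cH)$.

Suppose that $(b)$ holds, and let $L_1$ be a finitely generated subgroup of $[L_0,L_0]$ with support $A$. The fixed subgroup of $\sigma_i(L_1)$ in $H$ is infinite, so some nontrivial $\nu \in N_H$ commutes with $\sigma_i(L_1)$. If $i=1$, then $\nu$ fixes $L_1$ pointwise, so it preserves its support $A$. If $i=2$, then $\nu$ preserves the fixed subgroup of $\tau(L_1)$ in $G$, which is $A$.

Suppose now that $(a)$ holds: the group $\ad(L_0)$ preserves an infinite free factor $F \neq H$ of $(H,\cH)$. Let $E=K \cap F$. This group is normalized by $\ad(L_0)$, and it contains the commutators of elements of $\ad(L_0)$ with elements of $N_H \cap F$. If $E$ is trivial, then the infinite group $N_H \cap F$ commutes with $\ad(L_0)$, and we conclude as before. So we assume that $E$ is nontrivial. As a subgroup of $G$, it is normalized by $L_0$, hence nonelementary. By Lemma~\ref{Lem elementary}~$(4)$:
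\begin{itemize}
\item[$(\ast\ast)$] An element of $\Gamma$ which commutes with a finite index subgroup of $E$ fixes $L_0$ pointwise.
\end{itemize}

Choose a decomposition $H=F \ast F'$ relative to $\cH$. For $z \in F$, let $\tau'_z$ be the corresponding twist of $H$. It lies in $\Gamma$ for all $z$ in a finite index subgroup $F_0$ of $F$, and it commutes with $E$. Let $l \in L_0$, and denote by $\phi_l$ the element $\ad_l$ of $\Gamma$ viewed as an automorphism of $H$. By $(\ast\ast)$, it commutes with $\tau'_z$ for all $z \in F_0$. Fix $y \in F'-\{1\}$. Then $\phi_l(y) \notin F$ and
$$\tau'_z(\phi_l(y))=\phi_l(z)^{-1}\phi_l(y)\phi_l(z).$$
Let $u_l=\hd(\phi_l(y)) \in F$, for the decomposition $H=F \ast F'$. By \eqref{Eq head}, we get $u_lz^{-1}=\phi_l(z)^{-1}u_l$. In other words, $\phi_l$ acts on $F_0$ as the conjugation by $u_l$.

Since $L_0$ is infinite and $N_H$ has finite index in $H$, there are distinct $l,m \in L_0$ such that $\nu=u_l^{-1}u_m$ lies in $N_H$. The elements $\nu$ and $\ad_{l^{-1}m}$ of $\Gamma$ act in the same way on a finite index subgroup of $F$, hence on a finite index subgroup of $E$. By $(\ast\ast)$, they act in the same way on $L_0$. Therefore $\nu$ is nontrivial and preserves $L_0$, so it preserves $A$.
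\end{proof}

\subsection{Intersections with groups of twists}

Let $G=A \ast B$ be admissible. For $g \in G$, we set
$$X_g=\{a \in A \mid \ad_a^g \in N_H\}, \qquad Y_g=\{a \in A \mid \tau_a^g \in N_H\}.$$
These subgroups of $A$ are normalized by $A_0$ and only depend on the coset $N_Gg$. For $u \in A$, we have $X_{gu}=u^{-1}X_gu$ and $Y_{gu}=Y_g$. Note also that $gX_gg^{-1}=K \cap gAg^{-1}$. We say that $g$ is of \emph{inner type} if $X_g \neq \{1\}$, and of \emph{twist type} if $Y_g \neq \{1\}$. By $(\ast)$ and Lemma~\ref{Lem elementary}~$(3)$, the element $g$ is of both types if and only if $N_H$ meets $\delta^g(A)$ nontrivially.

\begin{prop}\label{Prop diagonal}
Let $G=A \ast B$ be admissible. No element of $G$ is of both types. Equivalently, $N_H \cap \delta^g(A)$ is trivial for every $g \in G$.
\end{prop}

\begin{proof}
The set of elements which are of both types is invariant under right multiplication by $A$. By \eqref{Eq delta}, it is also invariant under right multiplication by $B$. Suppose towards a contradiction that it is nonempty, hence equal to $G$.

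For $g \in G$, let $P_g=\ad^g(X_g) \times \tau^g(Y_g)$. This is a subgroup of $N_H$, hence of $H$. Neither of its two factors is virtually cyclic, by Lemma~\ref{Lem elementary}~$(2)$. By Lemma~\ref{Lem elementary}~$(1)$ applied in $(H,\cH)$, the group $P_g$ is contained in a unique peripheral subgroup $D_g$ of $H$.

For $u \in A$, we have $P_{gu}=P_g$, so $D_{gu}=D_g$. For $b \in B$, Lemma~\ref{Lem elementary}~$(3)$ provides a nontrivial element $a$ of $X_g \cap Y_g \cap X_{gb} \cap Y_{gb}$. Then $\delta_a^g=\delta_a^{gb}$ is a nontrivial element of $P_g \cap P_{gb}$, so $D_{gb}=D_g$. Thus $D=D_g$ does not depend on $g$.

An element $\nu \in N_G$ conjugates $P_g$ to $P_{\nu g}$, so it preserves $D$. In particular, the subgroup $K$ of $H$ normalizes $D$, and $K \subseteq D$ by malnormality. But $K$ is nontrivial and is normalized by the finite index subgroup $N_H$ of $H$. This contradicts Lemma~\ref{Lem elementary}~$(2)$ in $(H,\cH)$.
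\end{proof}

\begin{lem}\label{Lem types}
In case $(Z)$ of Lemma~\ref{Lem two cases}, every element of $G$ is of inner type. In case $(P)$, for each of the two decompositions $A \ast B$ and $\hA \ast \hB$, every element of $G$ is of exactly one type.
\end{lem}

\begin{proof}
Conjugating the decompositions, it suffices to treat the element $g=1$. Let $d \in N_H$ be a nontrivial automorphism preserving $A$, given by Proposition~\ref{Prop stabilizer}. If $d$ is not the identity on $A$, then $d(a) \neq a$ for some $a \in A_0$ by Lemma~\ref{Lem elementary}~$(4)$. Then $[d,\ad_a]=\ad_{d(a)a^{-1}}$ lies in $N_H$, and $1$ is of inner type. We now assume that $d$ is the identity on $A$, and use Lemma~\ref{Lem fixator}.

Consider case $(Z)$. If $d \notin \lambda(A) \times \rho(A)$, then $d$ conjugates $\lambda(A)$ to $\rho(A)$, and we replace $d$ by $[d,\lambda_u]$ for some nontrivial $u \in A_0$. So $N_H$ meets $\lambda(A) \times \rho(A)$ nontrivially, and by $(\ast)$ it meets $\lambda(A)$ or $\rho(A)$. Replacing $t$ by $t^{-1}$ if necessary, we may assume that it meets $\rho(A)$. Let $\Omega$ be the nonempty set of elements $g \in G$ such that $N_H$ meets $\rho^g(A)$ nontrivially. It is a union of cosets $N_Gg$, and $\Omega A=\Omega$. By \eqref{Eq rho} and $(\ast)$, if $g \in \Omega$, then $gt$ lies in $\Omega$ and is of inner type. Since there are finitely many cosets, the inclusion $\Omega t \subseteq \Omega$ is an equality. Hence $\Omega=G$, and every element of $G=\Omega t$ is of inner type.

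Consider case $(P)$, and write $d=\tau_a\beta$. If $a \neq 1$, then $1$ is of twist type by $(\ast)$. Suppose that $a=1$. Then $d=\beta$ is the identity on $\hB$, and it restricts to a nontrivial automorphism of $\hA=C \ast B$. So $d(u) \neq u$ for some $u \in \hA_0$. Writing $\widehat{\delta}$ for the map $\delta$ associated with $\hA \ast \hB$, we see that $N_H$ contains the nontrivial element $[d,\widehat{\delta}_u]=\widehat{\delta}_{d(u)u^{-1}}$. This contradicts Proposition~\ref{Prop diagonal}. So $1$ is of at least one type, and of exactly one by Proposition~\ref{Prop diagonal}. The two decompositions play symmetric roles.
\end{proof}

\subsection{Proof of Theorem~\ref{Theo inner}}

Let $\pi \colon \Gamma \to \Out(H,\cH)$ be the natural homomorphism, whose kernel is $N_H$. Let $\overline{\Gamma}=\pi(\Gamma)$ and $Q=\pi(N_G) \simeq N_G/K$. We suppose towards a contradiction that $Q$ is infinite, so that Corollary~\ref{Coro centralizer} applies.

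Let $G=A \ast B$ be admissible. There are only finitely many groups $X_g$ and $Y_g$, and each has finitely many conjugates in $A$. Let $A^{\circ}$ be the intersection of $A_0$ with all the $A$-conjugates of those which are nontrivial. By Lemma~\ref{Lem elementary}~$(3)$, it is a nontrivial normal subgroup of $A$, hence it is infinite. By construction, $\ad^g(A^{\circ}) \subseteq N_H$ when $g$ is of inner type, and $\tau^g(A^{\circ}) \subseteq N_H$ when $g$ is of twist type.

\medskip

\noindent{\bf Case $(Z)$.} By Lemma~\ref{Lem types}, the normal closure of $A^{\circ}$ in $G$ is contained in $K$. The twists in $\tau(A^{\circ})$ act trivially on the quotient of $G$ by this normal closure. Hence their commutators with elements of $N_G$ lie in $K$, that is, $\pi(\tau(A^{\circ}))$ centralizes $Q$. By Corollary~\ref{Coro centralizer} with $R=Q$, the group $\pi(\tau(A^{\circ}))$ is finite. So $1$ is of twist type, which contradicts Proposition~\ref{Prop diagonal}.

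\medskip

\noindent{\bf Case $(P)$.} For $g \in G$, define a homomorphism $\chi_g \colon A^{\circ} \to \overline{\Gamma}$ by $\chi_g(a)=\pi(\delta_a^g)$. It is injective by Proposition~\ref{Prop diagonal}. By \eqref{Eq delta}, for $b \in B$ and $u \in A$, we have
\begin{equation}\label{Eq chi}
\chi_{gb}=\chi_g, \qquad
\chi_{gu}=\begin{cases} \chi_g & \text{if $g$ is of inner type,} \\ \chi_g \circ \ad_u & \text{if $g$ is of twist type.} \end{cases}
\end{equation}
Moreover, for $\nu \in N_G$,
\begin{equation}\label{Eq equivariance}
\chi_{\nu g}=\ad_{\pi(\nu)} \circ \chi_g.
\end{equation}
By \eqref{Eq chi} and Lemma~\ref{Lem types}, the infinite group $R=\chi_g(A^{\circ})$ does not depend on $g$. By \eqref{Eq equivariance}, it is normalized by $Q$. So its centralizer in $\overline{\Gamma}$ is finite, by Corollary~\ref{Coro centralizer}. We draw two consequences.

First, if $g$ is of inner type, then \eqref{Eq chi} and \eqref{Eq equivariance} show that $\pi(N_G \cap gAg^{-1})$ centralizes $R$. Hence $K \cap gAg^{-1}$ has finite index in $gAg^{-1}$.

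Second, some element of $G$ is of twist type. Otherwise $\chi_g$ would not depend on $g$, and the infinite group $Q$ would centralize $R$. Conjugating the decomposition $G=\hB \ast C \ast B$, we may assume that $1$ is of twist type for $A \ast B$. It is then not of inner type, so
$$K \cap A=\{1\}.$$

All the above also applies to the decomposition $\hA \ast \hB$, and provides homomorphisms $\widehat{\chi}_g$ with a common image $\widehat{R}$. From now on, types refer to this decomposition. Let $\nu \in N_G \cap A$, and write $\nu=\nu_1 \ldots \nu_m$ as a reduced word in $A=\hB \ast C$. Since $C \subseteq \hA$, repeated use of \eqref{Eq chi} gives
$$\ad_{\pi(\nu)} \circ \widehat{\chi}_1=\widehat{\chi}_{\nu}=\widehat{\chi}_1 \circ \ad_{c(\nu)},$$
where $c(\nu) \in C$ is the ordered product of those syllables $\nu_j \in C$ for which $\nu_1 \ldots \nu_{j-1}$ is of twist type. If $c(\nu)=c(\nu')$, then $\pi(\nu^{-1}\nu')$ centralizes $\widehat{R}$. This centralizer is finite, and $\pi$ is injective on $N_G \cap A$. So the map $c \colon N_G \cap A \to C$ has finite fibers. In particular $C$ is infinite.

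Let $g \in A$. The infinite subgroup $gCg^{-1}$ of $g\hA g^{-1}$ is contained in $A$, so it meets $K$ trivially. By the first consequence above, $g$ is not of inner type, so it is of twist type. Therefore $c$ is the restriction of the retraction $\hB \ast C \to C$. The kernel of this retraction is infinite, so it has infinite intersection with $N_G$. This contradicts the finiteness of the fibers of $c$, and proves Theorem~\ref{Theo inner}.
\hfill\qedsymbol

\section{Commensurations of $G$ and conclusion}

\subsection{Algebraic characterization of inner automorphisms among commensurations}

In this subsection, $(G,\cF)$ has rank at least $3$ and $G$ is not isomorphic to $W_3$. We say that $f \in \Comm(G)$ is \emph{outer central} if there is a finite index subgroup $\Gamma_1$ of $\Aut(G,\cF^{(t)})$ such that, for every $\gamma \in \Gamma_1$, both $f\gamma f^{-1}$ and $f^{-1}\gamma f$ lie in $\Inn(G)\gamma$. We always take $\Gamma_1$ to be normal. Composing $f$ with an inner automorphism then preserves this property, with the same $\Gamma_1$.

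\begin{prop}\label{Prop central}
Every outer central commensuration of $G$ belongs to $\Inn(G)$.
\end{prop}

Let $G=A \ast B$ be admissible, and let $T$ be the Bass--Serre tree of this free product, with edge set $G$ and vertex set $G/A \amalg G/B$. The group $\Inn(G) \rtimes \tau(A)=\Inn(G) \rtimes \delta(A)$ acts on $T$, and the stabilizer of the edge $g$ is $\delta^g(A)$. Let $p \colon \Inn(G) \rtimes \tau(A) \to A$ be the projection.

\begin{lem}\label{Lem elliptic}
Let $\Lambda$ be a subgroup of $\Inn(G) \rtimes \tau(A)$ such that $p(\Lambda)$ has finite index in $A$. Then the fixed subgroup of $\Lambda$ is conjugate into $A$ or into $B$.
\end{lem}

\begin{proof}
Suppose that $\Lambda$ fixes an element of $G$ which is hyperbolic in $T$. Then $[\Lambda,\Lambda]$ fixes its axis pointwise, so it fixes two edges $g$ and $gu$ with $u \in A-\{1\}$. By \eqref{Eq delta}, the equality $\delta_a^g=\delta_a^{gu}$ forces $a$ to commute with $u$. So the nonelementary group $[p(\Lambda),p(\Lambda)]$ centralizes $u$, which is impossible. Hence every element of the fixed subgroup is elliptic. As edge stabilizers in $G$ are trivial, these elements have a common fixed vertex.
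\end{proof}

\begin{lem}\label{Lem local}
Let $f$ be outer central and let $G=A \ast B$ be admissible. There is a unique $h(A) \in G$ such that $f$ agrees with $\ad_{h(A)}$ on a finite index subgroup of $A$. Moreover, if $\gamma \in \Gamma_1$ preserves $A$, then $f\gamma f^{-1}=\gamma^{h(A)}$.
\end{lem}

\begin{proof}
Let $A_1$ be a finite index subgroup of $A$, contained in the domain of $f$, such that $\ad(A_1)$ and $\tau(A_1)$ lie in $\Gamma_1$. The group $f\tau(A_1)f^{-1}$ is contained in $\Inn(G) \rtimes \tau(A)$, projects onto $A_1$, and fixes $f(A_1)$ pointwise. By Lemma~\ref{Lem elliptic}, after composing $f$ with an inner automorphism, we may assume that $f(A_1) \subseteq A$ or $f(A_1) \subseteq B$.

Suppose that $f(A_1) \subseteq B$, so that $B$ is infinite. Write $A=A' \ast A''$, where $A'$ and $A''$ are nontrivial and $G=(A' \ast B) \ast A''$ is relative to $\cF$. There is $b \in B-\{1\}$ such that the twist $\gamma$ by $b$ for this decomposition lies in $\Gamma_1$. Write $f\gamma f^{-1}=\ad_c\gamma$. Pick nontrivial elements $a' \in A'$ and $a'' \in A''$, and let $x$ be a sufficiently divisible power of $a'a''$. Then $\gamma(x)$ is a power of $a'b^{-1}a''b$, so it is hyperbolic in $T$. On the other hand, $\gamma$ is the identity on $B$, so $f(\gamma(x))=cf(x)c^{-1}$ lies in $cBc^{-1}$ and is fixed by $\delta^c(A_1)$. Therefore $\gamma(x)$ is fixed by $f^{-1}\delta^c(A_1)f$, which contradicts Lemma~\ref{Lem elliptic}.

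So $f(A_1) \subseteq A$. The same argument shows that $f^{-1}$ sends a finite index subgroup of $A$ into a conjugate of $A$, which is $A$ by malnormality. Hence $f$ preserves the commensurability class of $A$. Applying this to the conjugate decompositions, we see that $f$ permutes the commensurability classes of the conjugates of $A$.

Let $a \in A_1$. The automorphism $f\tau_af^{-1}$ lies in $\Inn(G)\tau_a$ and is the identity on a finite index subgroup of $A$, so it equals $\tau_a$. Thus $f\delta_af^{-1}=\ad_{f(a)}\tau_a$. Fix $b \in B-\{1\}$, and let $y \in G-A$ be such that $f$ sends the class of $bAb^{-1}$ to the class of $yAy^{-1}$. Since $\delta_a$ preserves $bAb^{-1}$, the automorphism $\ad_{f(a)}\tau_a$ preserves $yAy^{-1}$. This means that $f(a)\tau_a(y) \in yA$. By \eqref{Eq head}, we get $f(a) \, \hd(y) \, a^{-1}=\hd(y)$. So $f$ agrees on $A_1$ with the conjugation by $\hd(y)$.

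This proves the existence of $h(A)$, and uniqueness follows from Lemma~\ref{Lem elementary}. Finally, if $\gamma \in \Gamma_1$ preserves $A$, then $f\gamma f^{-1}$ and $\gamma^{h(A)}$ both lie in $\Inn(G)\gamma$ and agree on a finite index subgroup of $h(A)Ah(A)^{-1}$. So they are equal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop central}]
Let $f$ be outer central, with domain $U$. Let $G=A \ast B$ be the admissible decomposition given by Lemma~\ref{Lem two cases}. For $g \in G$, we write $h(g)=h(gAg^{-1})$. The function $h$ is invariant under right multiplication by $A$, and
\begin{equation}\label{Eq h}
h(kg)=f(k)h(g)k^{-1} \qquad \text{for } k \in U.
\end{equation}
It suffices to show that $h$ is constant, since \eqref{Eq h} then says that $f=\ad_{h(1)}$ on $U$.

By Lemma~\ref{Lem local}, an element of $\Gamma_1$ which preserves both $gAg^{-1}$ and $g'Ag'^{-1}$ fixes $h(g)^{-1}h(g')$. Let $b \in B$. The group $\delta^g(A)$ preserves $gAg^{-1}$ and $gbAb^{-1}g^{-1}$, and the fixed subgroup of each of its finite index subgroups is $gBg^{-1}$. Therefore
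\begin{equation}\label{Eq hb}
h(g)^{-1}h(gb) \in gBg^{-1}.
\end{equation}

\noindent{\bf Case $(Z)$.} Choose $a \in A-\{1\}$ with $\rho_a \in \Gamma_1$. The automorphism $\rho_a^g$ preserves $gAg^{-1}$ and $gtAt^{-1}g^{-1}$, and it fixes no nontrivial element of $g\langle t \rangle g^{-1}$. So \eqref{Eq hb} gives $h(gt)=h(g)$. As $A$ and $t$ generate $G$, the function $h$ is constant.

\medskip

\noindent{\bf Case $(P)$.} Set $\Phi(g)=h(g)g$, so that $f$ sends the commensurability class of $gAg^{-1}$ to that of $\Phi(g)A\Phi(g)^{-1}$. For $a \in A$, we have $\Phi(ga)=\Phi(g)a$. For $b \in B-\{1\}$, we have $\Phi(gb)=\Phi(g)b'$ with $b' \in B$, by \eqref{Eq hb}. Moreover $b' \neq 1$, because $gAg^{-1}$ and $gbAb^{-1}g^{-1}$ are not commensurable. Define $\widehat{h}$ and $\widehat{\Phi}$ in the same way from the decomposition $\hA \ast \hB$, and let
$$d(g)=\Phi(g)^{-1}\widehat{\Phi}(g).$$
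By \eqref{Eq h} and its analogue for $\widehat{h}$, the element $d(g)$ only depends on the coset $Ug$. So $d$ takes finitely many values. If $x$ is a nontrivial element of one of the three groups $\hB$, $C$, $B$, the above relations give
$$d(gx)=x'^{-1} \, d(g) \, x'',$$
where $x'$ and $x''$ are nontrivial elements of that same group.

Choose $g$ such that $d(g)$ has maximal syllable length in $G=\hB \ast C \ast B$, and suppose that $d(g) \neq 1$. One of the three factors contains neither the first nor the last syllable of $d(g)$. For a nontrivial $x$ in this factor, $d(gx)$ is longer than $d(g)$, a contradiction. So $d$ is identically $1$, that is, $h=\widehat{h}$. This function is invariant under right multiplication by $A$ and by $\hA$, hence it is constant.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{Theo relative}]
Identify $\Gamma$ with $\theta(\Gamma)$. By Theorem~\ref{Theo inner}, the normal subgroup $K=\Gamma \cap \Inn(G) \cap \Inn(H)$ of $\Gamma$ is a finite index subgroup of both $G$ and $H$. So $\Aut(G)$ and $\Aut(H)$ both embed in $\Comm(K)$. The two embeddings agree on $\Gamma$, where they are given by the action of $\Gamma$ on $K$ by conjugation.

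Let $\Gamma'$ be the finite index subgroup of $\Gamma$ which acts trivially on the finite set $K \backslash H$. For $h \in H$ and $\gamma \in \Gamma'$, we have $h\gamma(h)^{-1} \in K$, so
$$\ad_h \, \gamma \, \ad_h^{-1}=\ad_{h\gamma(h)^{-1}} \, \gamma \in \Inn(G)\gamma.$$
Since $\Gamma'$ contains a finite index subgroup of $\Aut(G,\cF^{(t)})$, every $\ad_h$ is an outer central commensuration of $G$. By Proposition~\ref{Prop central}, we have $\Inn(H) \subseteq \Inn(G)$ in $\Comm(K)$. By symmetry, this inclusion is an equality.

Let $f \colon G \to H$ be the isomorphism defined by $\ad_{f(g)}=\ad_g$. For $\gamma \in \Gamma$ and $g \in G$, we have
$$\ad_{f(\gamma(g))}=\gamma \, \ad_g \, \gamma^{-1}=\ad_{\theta(\gamma)(f(g))},$$
so $\theta(\gamma)=f\gamma f^{-1}$. If $f'$ also induces $\theta$, then $f^{-1}f'$ commutes with $K$, so it fixes $K$ pointwise. By Lemma~\ref{Lem elementary}~$(4)$, we get $f=f'$.
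\end{proof}

\begin{proof}[Proof of Theorem~\ref{Theo main}]
Let $G=G_1 \ast \ldots \ast G_k \ast F_r$ be a Grushko decomposition, in which the $G_i$ are nontrivial, freely indecomposable and not infinite cyclic. The corresponding free factor system $\cF$ has rank at least $3$. Every automorphism of $G$ permutes the classes $[G_i]$, so every finite index subgroup of $\Aut(G)$ is $\cF$-full. The same holds for $H$, and Theorem~\ref{Theo relative} applies. For $H=G$, the existence and the uniqueness of $f$ say that $\Aut(G) \to \Comm(\Aut(G))$ is surjective and injective.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Coro loop}]
Let $\cF=\{[\langle x_1 \rangle],\ldots,[\langle x_n \rangle]\}$. The finite index subgroups of $\Sigma\Aut(F_n)$ are $\cF$-full. By Theorem~\ref{Theo relative}, an isomorphism between two of them is the conjugation by a unique $f \in \Aut(F_n)$. We have to show that $f \in \Sigma\Aut(F_n)$.

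Fix $j$. The conjugacy class of $f(x_j)$ is fixed by a finite index subgroup of $\Sigma\Aut(F_n)$. Let $x_i$ be a letter occurring in the cyclically reduced form of $f(x_j)$, and let $A$ be generated by the other letters. The decomposition $F_n=A \ast \langle x_i \rangle$ is admissible, and the stabilizer of $f(x_j)$ in $\Inn(F_n) \rtimes \tau(A)$ projects onto a finite index subgroup of $A$. By Lemma~\ref{Lem elliptic} and the choice of $i$, the element $f(x_j)$ is conjugate into $\langle x_i \rangle$. As it is not a proper power, it is conjugate to $x_i^{\pm 1}$.
\end{proof}

\end{document}
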